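\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{ass}[prop]{Assumption}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\oF}{\overline{F}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Spec}{Spec}
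\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Nm}{Nm}

\title[Boundedness of Fano threefolds]{Boundedness of Fano threefolds in every positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Fix $\epsilon>0$ and a prime $p$. We prove that the $\epsilon$-log canonical Fano threefolds of characteristic $p$ form a bounded family. Combined with the known results in zero and large characteristic, this gives the Borisov--Alexeev--Borisov conjecture for Fano threefolds over $\Spec\bZ$. The proof uses neither the threefold minimal model program nor vanishing theorems of Kodaira type, and it includes $p=2,3,5$.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the boundedness of singular Fano varieties in positive characteristic. We begin with the class of varieties in question.

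\begin{defn}
Let $0<\epsilon\le 1$. A normal projective variety $X$ over an algebraically closed field is an \emph{$\epsilon$-lc Fano variety} if $-K_X$ is $\bQ$-Cartier and ample, and every prime divisor $E$ over $X$ has log discrepancy $A_X(E)\ge\epsilon$.
\end{defn}

The Borisov--Alexeev--Borisov (BAB) conjecture predicts that in each dimension these varieties are geometric fibers of a single projective morphism of finite type. Alexeev \cite{Ale} proved this for surfaces. In higher dimension the following is known.

\begin{thm}\label{thm:known}
Fix $\epsilon>0$.
\begin{enumerate}
\item \cite{Bir} In characteristic zero, the $\epsilon$-lc Fano varieties of any fixed dimension are bounded.
\item \cite{Liu}, \cite[Theorem 1.2]{Jiang} There is an integer $P_*>5$ such that the $\epsilon$-lc Fano threefolds of all characteristics $p>P_*$ are bounded over $\Spec\bZ$.
\end{enumerate}
\end{thm}

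For threefolds in characteristic $p>5$ there are several earlier partial results. Zhuang \cite{Zh} bounded $\vol(-K_X)$ when $-K_X$ has Seshadri constant greater than $2+\epsilon$ at a smooth point. He pointed out that without this hypothesis a bound was unknown even for terminal threefolds of Picard number one. Das \cite{Das} bounded the volume in the presence of a klt Calabi--Yau boundary with coefficients in a DCC set, and Sato \cite{Sato} obtained boundedness results for fixed Gorenstein index. These works and Theorem \ref{thm:known}(2) rely on the minimal model program (MMP) and on properties of klt singularities that fail for small primes.

Our main result has no condition on the prime.

\begin{thm}\label{thm:main}
For every $\epsilon>0$ and every prime $p$ there is an integer $N>0$ such that, for every $\epsilon$-lc Fano threefold $X$ of characteristic $p$, the divisor $-NK_X$ is Cartier and very ample and $(-K_X)^3\le N$. In particular these threefolds form a bounded family.
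\end{thm}

Only finitely many primes are missing from Theorem \ref{thm:known}, so we obtain:

\begin{cor}
For every $\epsilon>0$, the $\epsilon$-lc Fano threefolds of all characteristics are bounded over $\Spec\bZ$. In particular this holds for Fano threefolds with terminal or canonical singularities.
\end{cor}

The papers quoted in Theorem \ref{thm:known} also treat weak log Fano pairs with arbitrary boundary. We do not prove that variant here, and our constant $N$ is not effective.

The main tool is the description of the log discrepancy of a valuation as the norm of the Cartier operator, for which see Canton \cite{Can} and compare Temkin's K\"ahler seminorm \cite{Tem}. We show that a filtration compatible with the Cartier operator is computed by valuations of controlled log discrepancy (Lemma \ref{lem:boundary}). No Frobenius splitting is needed for this. One consequence is a Koll\'ar--Shokurov connectedness principle for all $p$, the tool whose absence shaped the arguments of \cite{Zh}; for $p>5$ see \cite{NT}.

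The proof then has three steps. First we bound log canonical thresholds on bounded threefolds. Following the characteristic zero method of Jiao \cite{Jiao} and Bie--Du--Yu \cite{BDY}, we project to a surface. Their formula for the discriminant in terms of roots fails under wild ramification, and we replace it by a convexity estimate. Second we prove birational boundedness, combining connectedness with a version of Nadel's differentiation argument \cite{Nad}. The third step passes from birational boundedness to boundedness. In characteristic zero this uses the MMP and the invariance of plurigenera. Here we study the sections that lift from one special fiber of the birational family. They form an algebra that is saturated in the spirit of Shokurov \cite{Sho}, and this is enough to produce a Zariski decomposition on the generic fiber. Keel's theorem \cite{Keel} finishes the proof.

Section \ref{sec:prelim} contains the results on valuations and connectedness. The three steps are carried out in Sections \ref{sec:lct}, \ref{sec:bir} and \ref{sec:bdd}.

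\section{Preliminary}\label{sec:prelim}

\subsection{Notation and conventions}\label{sec:conv}

The ground field $k$ is algebraically closed of characteristic $p>0$, and $q=p^e$. Our statements are insensitive to extension of $k$, so we take $k$ uncountable. Projective log resolutions exist in dimension at most three \cite{CP}. The boundary of a pair may have negative coefficients. The letters $C$ and $\delta$ denote positive constants that depend only on the fixed data and may change from line to line.

A projective variety, divisor or ideal is \emph{bounded} if it is defined by equations of bounded degree in a projective space of bounded dimension. Over $k$, normalizations and log resolutions of bounded data can be chosen bounded, by Noetherian induction. We also use bounded regular resolutions of geometrically integral surfaces over fields $\kappa=k(T)$, where $T$ is a varying curve. To get these, take the ultraproduct of a sequence of counterexamples and resolve it. Its ground field again has a $p$-basis $\{\tau\}$. Regularity is a rank condition on the Jacobian matrix augmented by $d/d\tau$, so this resolution descends to almost all terms of the sequence, a contradiction.

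On a regular variety $Y$ we have $v(D)\le\mult_y D\cdot A_Y(v)$ for $D\ge0$ and $y$ in the center of $v$. If $N$ is nef and big on a threefold, the form $(D,D')\mapsto N\cdot D\cdot D'$ has exactly one positive eigenvalue (Hodge index theorem), and for big $D$ the Khovanskii--Teissier inequality gives
\begin{equation}\label{eq:KT}
\vol(D)\le (D\cdot N^2)^3/(N^3)^2 .
\end{equation}

\subsection{Valuations and the Cartier operator}

Let $K$ be the function field of a threefold and put $\bK=\bigoplus_{n\in\bZ}(\Omega^3_{K/k})^{\otimes(-n)}$. Its degree $n$ part consists of the rational sections of $-nK_X$ on any model $X$. In Section \ref{sec:bdd} we also use the bigraded ring $\bK[u^{\pm1}]$, to which this subsection applies unchanged. \emph{All elements are homogeneous.} A \emph{valuation} on $\bK$ is a real function $w$ on nonzero elements that is additive on products, ultrametric in each degree, and zero on $k^*$. A \emph{semivaluation} on a subring may also take the value $\infty$. We use the topology of pointwise convergence.

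The Cartier operator on $3$-forms extends to $\bK$ by $\Tr^e(h^q\eta)=h\Tr^e(\eta)$, and by zero in the remaining degrees. A \emph{log form} is a nonzero element $J=\dlog y_1\wedge\dlog y_2\wedge\dlog y_3$ with $y_i\in K$. It has degree $-1$, and $\Tr^e(J)=J$. We define the lower semicontinuous function
\[
A(w)=\sup_J\,(-w(J)).
\]
Suppose that $v=w|_K$ has a center on a normal $\bQ$-Gorenstein model $X$, and put $A_X(v)=\sup_J(-v(\Div_XJ))$. There is a number $c(w)$ such that
\begin{equation}\label{eq:shift}
w(f)=v(\Div_X f)+c(w)\deg f,\qquad A(w)=A_X(v)+c(w).
\end{equation}
Log forms have at most simple poles, so $A_X$ is the usual log discrepancy on divisorial valuations. On a smooth model $Y$ we have $A_Y(v)\ge\sum v(y_i)$ for local coordinates $y_i$. Passing to a log resolution, we see that an inequality $A_X(v)\ge\sum\lambda_iv(\mathfrak a_i)$ with real $\lambda_i$ holds for all $v$ once it holds for divisorial $v$.

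\begin{lem}\label{lem:norm}
If $A(w)<\infty$, then $w(\Tr^ef)\ge w(f)/q-(1-1/q)A(w)$.
\end{lem}

\begin{proof}
We may take $e=1$. Choose $J$ with $-w(J)>A(w)-\eta$, and let $\theta_i=y_i\,\partial/\partial y_i$. For $g\in K^*$ the element $(\theta_ig/g)J$ is a log form or zero, so $w(\theta_ig)\ge w(g)-\eta$. Write $f=h^pgJ$. Then $\Tr f=hg_0J$, where $g_0^p=\prod_i(1-\theta_i^{p-1})g$. Hence $w(\Tr f)\ge w(f)/p+(1-1/p)w(J)-3\eta$. Now let $\eta\to0$.
\end{proof}

\begin{defn}
A graded $k$-algebra $R\subset\bK$ with an element $c\in R$ is \emph{admissible} if $\Tr(R)\subset R$ and $R[c^{-1}]=\bigoplus_{n\in\bZ}H^0(U,-nK_U)$ for a smooth affine model $U$ (with $u^{\pm1}$ adjoined in the bigraded case). A \emph{filtration} on $R$ is a function $F$ satisfying the axioms of a valuation, except that only $F(fg)\ge F(f)+F(g)$ is required, and such that $\oF(f)=\lim F(f^n)/n$ is finite for $f\neq0$. For $a\ge 0$, it is \emph{$a$-stable} if $F(\Tr^ef)\ge F(f)/q-a$ for all $e$ and $f$.
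\end{defn}

\begin{lem}\label{lem:boundary}
Let $F$ be a filtration on an admissible ring $(R,c)$.
\begin{enumerate}
\item The valuations $w\ge F$ with $A(w)\le a$ and $w(c)\le b$ form a compact set.
\item There is a compact set $\partial F$ of semivaluations $w\ge F$ with $\oF=\min_{w\in\partial F}w$ and the following property. For every nonempty open $\cN\subset\partial F$, some $g\in R$ attains its minimum over $\partial F$ only on $\cN$. For such a $g$ and every $f\in R$,
\begin{equation}\label{eq:peak}
\inf_{w\in\cN}w(f)\le\lim_{n\to\infty}\bigl(\oF(g^nf)-n\oF(g)\bigr)\le\sup_{w\in\cN}w(f).
\end{equation}
\item If $F$ is $a$-stable, every $w\in\partial F$ with $w(c)<\infty$ is a valuation with $A(w)\le a$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $0\ne h\in R$. A smooth affine variety is $F$-regular, so $\Tr^e(rh/c^l)=1$ for some $e,l$ and $r\in R$. Iterating, with $\sigma=1+q+\dots+q^{t-1}$, we get
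\[
\Tr^{et}\bigl((hg^{q-1})^\sigma\,g\,r^\sigma c^{l(q^t-\sigma)}\bigr)=c^lg\qquad(g\in R).
\]
Letting $t\to\infty$, every $a$-stable filtration $G\ge F$ satisfies
\begin{equation}\label{eq:izumi}
G(c^lg)\ge \overline G(hg^{q-1})/(q-1)-C,
\end{equation}
with $C$ independent of $G$ and $g$. By Lemma \ref{lem:norm} this applies to the valuations in (1). With $g=1$ it bounds $w(h)$ from above, and (1) follows from Tychonoff's theorem.

The semivaluations $w\ge F$ form a compact set on which $\oF(f)=\min w(f)$ \cite[Theorem 1.3.1]{Ber}. By Zorn's lemma there is a minimal closed subset $\partial F$ with the same property. Minimality gives $g$, and \eqref{eq:peak} follows from $\oF(g^nf)=\min_{\partial F}(nw(g)+w(f))$.

For (3), suppose $w(h)=\infty$. Take $g$ as in (2) for a small neighbourhood of $w$. Then \eqref{eq:izumi} for $g^n$ contradicts \eqref{eq:peak}. So $w$ is a valuation. Given a log form $J$, choose $h\in R$ with $hJ\in R$. Since $\Tr^e((g^nh)^qJ)=g^nhJ$, letting $e\to\infty$ gives $F(g^nhJ)\ge\oF(g^nh)-a$. By \eqref{eq:peak} we get $w(J)\ge-a$.
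\end{proof}

\subsection{Connectedness}

The next proof interpolates between two valuations, as in the study of normalized volumes \cite{XZ,BLQ}.

\begin{prop}\label{prop:conn}
Let $X$ be a quasi-projective klt threefold, $\fc$ an ideal and $\lambda\in\bQ_{>0}$. Let $\pi:W\to X$ be a log resolution, and let $Z\subset W$ be the union of the divisors $E$ with $A_X(E)<\lambda\ord_E(\fc)$.
\begin{enumerate}
\item For every closed point $x$, the set $Z\cap\pi^{-1}(x)$ is connected.
\item If $X$ is Fano and $\fc\otimes\cO_X(-NK_X)$ is globally generated, where $NK_X$ is Cartier and $\lambda N\le1$, then $Z$ is connected.
\end{enumerate}
\end{prop}

\begin{proof}
In (1) we take $X$ affine and $N=0$. The ring $R=\bigoplus_{n\ge0}H^0(X,-nK_X)$ is normal, finitely generated and admissible. Let $\mathfrak n$ be its homogeneous maximal ideal (the one over $x$ in case (1)). Suppose that the set in question is a disjoint union of nonempty closed sets $Z_0$ and $Z_1$.

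Fix a small rational $\eta>0$. Let $\cK$ be the set of valuations $w\ge0$ on $R$ such that, with $v=w|_K$,
\[
A(w)\le1,\qquad \lambda v(\fc)+c(w)\ge1+\eta,\qquad c(w)\ge\eta,
\]
and also $v(\fm_x)\ge\eta$ in case (1). As $X$ is klt, $\cK$ is compact by Lemma \ref{lem:boundary}(1). Apart from $A$, each left hand side is a nonnegative combination of functions $w(V)=\min_{f\in V}w(f)$, with $V\subset R$ finite dimensional. This is where $\lambda N\le1$ is used. So if $w,w'\in\cK$, $w''\ge(1-s)w+sw'$ on $R$ and $A(w'')\le1$, then $w''\in\cK$.

On $\cK$ we have $A_X(v)<\lambda v(\fc)$, so $v$ is centered in $Z_0$ or in $Z_1$. This splits $\cK$ into compact sets $\cK_0$ and $\cK_1$, both nonempty for small $\eta$. Choose $V_0,V_1\subset V$ with $w(V_i)-w(V)=v(I_{Z_i})$ for all $w$. We may assume that $w(V)$ attains its maximum over $\cK$ at some $w_1\in\cK_1$. Retracting to monomial valuations on a log resolution of all the ideals involved makes this a rational linear program. Hence we may take $w_1$ to be a divisorial valuation of $R$ centered at $\mathfrak n$. By Izumi's theorem \cite{Rees}, $w_1\le Cw$ on $R$ for every $w\in\cK$.

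Fix $w_0\in\cK_0$. Let $t\le 1$ be maximal such that some $w\in\cK_0$ satisfies $w\ge(1-t)w_0+tw_1$. Suppose $t<1$, and put
\[
F_s(f)=\sup_{f=\sum f_i}\ \min_i\bigl((1-s)w(f_i)+sw_1(f_i)\bigr).
\]
This filtration is $1$-stable by Lemma \ref{lem:norm}, and $(1-s)w+sw_1\le F_s\le(1+Cs)w$. Let $f$ be the product of $c$ with bases of $V$ and $V_0$. Lemma \ref{lem:boundary} gives $w_s\in\cK$ with $w_s\ge F_s$ and $w_s(f)\le(1+Cs)w(f)$. As $s\to0$, $w_s$ tends to $w$ on each factor of $f$. So $w_s(V_0)>w_s(V)$ and $w_s\in\cK_0$ for small $s$. This contradicts the choice of $t$.

Therefore some $w\in\cK_0$ satisfies $w\ge w_1$. But then $w(V)=w(V_1)\ge w_1(V_1)>w_1(V)$, against the choice of $w_1$.
\end{proof}

The following consequence is related to the Witt rationality of klt threefolds \cite{HW}. Let $\ell\neq p$ be a prime.

\begin{cor}\label{cor:H1}
If $\pi:Y\to X$ is a projective resolution of a klt threefold and $x$ is a closed point, then $H^1(\pi^{-1}(x),\bQ_\ell)=0$.
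\end{cor}

\begin{proof}
We may shrink $X$ and blow up $Y$, so assume that $Y$ is a log resolution and $\Pi=\pi^{-1}(x)_{\rm red}$ is a divisor. Choose an ideal $\fc$ with $\fc\cO_Y=\cO_Y(-G)$, where $-G$ is $\pi$-ample and $G+\mathrm{Exc}(\pi)$ has snc support. After multiplying $\fc$ by a high power of $\fm_x$ and perturbing, its log canonical threshold $\lambda$ is computed by a single divisor $E$ on $Y$, and $E\subset\Pi$.

By proper base change, a connected \'etale cover of $\Pi$ extends to an \'etale cover $Y'\to Y$ over an \'etale neighbourhood of $x$. The Stein factorization $X'$ of $Y'\to X$ is klt. Proposition \ref{prop:conn}(1) on $X'$, with exponent slightly above $\lambda$, shows that the preimage $E'$ of $E$ is connected. So $\Pic(\Pi)\to\Pic(E)$ is injective on $\ell$-power torsion.

Suppose $H^1(\Pi,\bQ_\ell)\ne0$. Then the image of $\Pic^0(\Pi)_{\rm red}$ in $\Pic^0(E)$ is a nonzero abelian variety. Its dual $B$ receives a nonconstant map from $E$, and the pullback $\alpha:E'\to B$ of this map by $[\ell^n]$ comes from a cover $Y'$ as above. Let $I\subset\cO_{E'}$ be the inverse image of the ideal of two general points of $\alpha(E')$. Since $[\ell^n]$ multiplies ample classes by $\ell^{2n}$, the sheaf $I^{4N}(-N\lambda G)$ is globally generated for $n\gg0$ and sufficiently divisible $N$.

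Let $\mathcal J\subset\cO_{Y'}$ be the preimage of $I^{4N}$. By Serre vanishing, $\mathcal J(-N\lambda G)=\fc'\cO_{Y'}$ for an ideal $\fc'$ on $X'$. By adjunction to $E'$, the crepant pullback of $(X',\fc'^{1/N})$ is not lc along either of the two fibers of $\alpha$. After decreasing the exponent slightly, it is still not lc along both, and it is klt elsewhere. This contradicts Proposition \ref{prop:conn}(1).
\end{proof}

\section{Log canonical thresholds}\label{sec:lct}

In this section we prove an analog of Birkar's theorem on singularities of linear systems \cite{Bir}.

\begin{thm}\label{thm:lct}
Let $(Y,\Delta^+-\Delta^-)$ be an $\epsilon$-lc pair, with $\Delta^\pm$ effective $\bQ$-divisors. Assume one of the following.
\begin{enumerate}
\item $Y$ is a bounded regular geometrically integral surface over the function field of a curve over $k$, and $\deg\Delta^+$ is bounded.
\item $Y$ is a bounded smooth threefold over $k$, and the degrees of $\Delta^+$, $\Delta^-$ and $\Supp\Delta^-$ are bounded.
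\end{enumerate}
Then $A_{Y,\Delta^+-\Delta^-}\ge\delta A_Y$.
\end{thm}

We write $\Phi=A_{Y,\Delta}$, where $\Delta=\Delta^+-\Delta^-$. The first lemma is the surface estimate of \cite{Jiao} and \cite[Proposition 3.1]{BDY}. We recall the proof to show that it holds in every characteristic.

\begin{lem}\label{lem:surface}
Let $(S,b\Gamma+\Delta_1-\Delta_2)$ be an $\epsilon$-lc pair on a regular surface germ essentially of finite type over $k$. Assume that $\Gamma$ is regular, that the $\Delta_i\ge0$ do not contain $\Gamma$, and that $\Delta_1\cdot\Gamma\le s$, where $s\ge1$. Then every valuation $w$ has log discrepancy at least $\delta w(\Gamma)$, with $\delta=\epsilon^2/4s$.
\end{lem}

\begin{proof}
Blow up closed points successively. For a component $D$ of the total transform of $\Gamma$, let $m_D$ be its multiplicity and $a_D$ its log discrepancy. We show by induction that $a_D\ge\delta m_D+\epsilon/2$. This is clear if $m_D\le2s/\epsilon$. Blowing up a point on one component $D$, or on two components $D,D'$, gives a curve $E$ with
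\[
(m_E,a_E)=(m_D,\,a_D+1-\mu)\quad\text{or}\quad(m_D+m_{D'},\,a_D+a_{D'}-\mu).
\]
Here $\mu$ is the multiplicity of the strict transform of $\Delta_1-\Delta_2$, and $\mu\le s/m_E$ by the projection formula. If $m_E>2s/\epsilon$ then $\mu\le\epsilon/2$, and the inequality for $E$ follows.
\end{proof}

The main case of the theorem is the following one.

\begin{ass}\label{ass}
We are in case (2), and $\Delta=b\Gamma+\Delta_1-\Delta_2$, where $\Gamma$ is a bounded smooth prime divisor not contained in $\Delta_1\le\Delta^+$ or $\Delta_2\le\Delta^-$. The valuation $v$ is divisorial and centered at a closed point $o$, with $v(\Gamma)=1$ and $\Phi(v)<\epsilon/2$.
\end{ass}

Choose sections $s_0,\dots,s_3$ of a sufficiently ample bounded line bundle, general subject to $s_1|_\Gamma=0$ and $s_2(o)=s_3(o)=0$. Put $(x,y,z)=(s_1,s_2,s_3)/s_0$ and $\omega=dx\wedge dy\wedge dz$. The curve $\Gamma\cap\{s_2=0\}$ is smooth and not contained in $\Supp(\Delta_1+\Delta_2)$. At $o$, and at the points where this curve meets $\Xi=\Gamma\cap\Supp\Delta_1$, the function $x$ is a local equation of $\Gamma$ and $\beta=(x,y):Y\dashrightarrow\bA^2$ is a smooth morphism.

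Let $s$ be a bounded section with $s(o)\ne0$ that vanishes on $\Div(s_1)-\Gamma$ and on the zeros of $\omega$. For each component of $\Delta_2$, choose a bounded section $g_i$ that vanishes on it and defines it near $o$. Let $\Theta$ be a bounded multiple of $\Div(s_0s\prod g_i)$ with $\pm\Div\omega\le\Theta$, and put
\[
V_d=k[x^{\pm1}]\cdot H^0(Y,d\Theta),\qquad \Lambda=\textstyle\bigcup_dV_d .
\]
For $\tau\ge0$, let $Q_\tau$ be the set of semivaluations $w$ on $\Lambda$ with $w\ge v-\tau d$ on $V_d$ for all $d$. They all have $w(x)=1$.

The restriction $\bar v$ of $v$ to $k(x,y)$ is a divisorial point of the Berkovich line over $k((x))$. We recall the structure of the segment from $\ord_x$ to $\bar v$ \cite{Mac,FJ}. Along it, one raises the values of successive key polynomials $\phi\in k[x,y]$, which are monic in $y$ and irreducible over $k((x))$. We parametrize the segment as $\zeta_\alpha$, $0\le\alpha\le\bar\alpha$, where $\alpha=\zeta_\alpha(\phi)/\deg_y\phi$. The degree $m(\alpha)=\deg_y\phi$ takes values $1=m_0<m_1<\dots<m_n$, each dividing the next, on intervals with endpoints $0=\alpha_0<\alpha_1<\dots<\alpha_{n+1}=\bar\alpha$. For rational $\alpha$, write $\frac1{b(\alpha)}\bZ$ for the value group of $\zeta_\alpha$. On $[\alpha_j,\alpha_{j+1}]$ this group is generated by $1/m_j$ and $m_j\alpha$, and $b(\alpha_j)=m_j$. Finally,
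\begin{equation}\label{eq:tree}
0\le\bar v(P)-\zeta_\alpha(P)\le(\bar\alpha-\alpha)\deg_yP\quad(P\in k(x)[y]),\qquad A_{\bA^2}(\bar v)=1+\int_0^{\bar\alpha}m(\alpha)\,d\alpha.
\end{equation}
The first formula comes from $\phi$-adic expansion and the second from point blow-ups, so both hold in every characteristic.

\begin{lem}\label{lem:lift}
After replacing $v$ by a valuation as in Assumption \ref{ass} with the same $\bar v$ and no larger $\Phi$, the following holds. For every rational $\alpha<\bar\alpha$, some point of $Q_{C(\bar\alpha-\alpha)}$ restricts to $\zeta_\alpha$.
\end{lem}

\begin{proof}
The valuation $v$ is obtained by point blow-ups from the regular surface germ $Y\times_{\bA^2}\Spec\cO_{\bar v}$. Let $P$ be the last center that lies on only one component $D$ of the special fiber. In coordinates $(u_1,u_2)$ at $P$ with $D=\{u_1=0\}$, the valuation $v$ is proportional to the monomial valuation with weights $(1,\rho_0)$. The monomial valuations with weights $(1,\rho)$, $0\le\rho\le\rho_0$, normalized to take the value $1$ on $x$, all restrict to $\bar v$. On them $\Phi$ is piecewise linear with rational breaks. Replace $v$ by the minimizer with the least $\rho$, and repeat the construction if $\rho=0$. We never reach the original special fiber, where $\Phi\ge1-b\ge\epsilon$. So we end with $\rho>0$, and the left derivative of $\Phi$ at $\rho$ is negative.

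Choose $N$ with $N\Delta_1$ integral, and a local equation $G$ of $N\Delta_1$ at $o$ with poles at most $CN\Div(s_0)$. The sign of the derivative says that the initial form of $G$ at $v$ has $u_2$-degree $j\ge N$. Write $v(G)=a_1/a_2$, and let $Z$ be the part of the divisor $\{G^{a_2}=\lambda x^{a_1}\}$ that dominates $\bA^2$, for general $\lambda\in k$. Let $E$ be the exceptional curve of $v$ and let $e=\ord_E(u_1)$. On $E$ the function $G^{a_2}/x^{a_1}$ has degree at least $a_2j/e$, and $E$ has multiplicity at least $e$ in the fiber. So the branches of $Z$ through general points of $E$ have total degree at least $N_0=a_2N$ over the completion of $k(x,y)$ at $\bar v$. They avoid the strict transform of $\Theta$, so their semivaluations are $\ge v$ on $\Lambda$.

Over $k(x)$, the cycle $Z$ is a curve of degree at most $CN_0$. If $f\in V_d$ vanishes on no component of $Z$, then $\Nm_Z(f)\in k(x)(y)$ has degree at most $CdN_0$. By \eqref{eq:tree},
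\begin{equation}\label{eq:normest}
|\bar v(\Nm_Zf)-\zeta_\alpha(\Nm_Zf)|\le CdN_0(\bar\alpha-\alpha).
\end{equation}
The value of a norm is the sum of the values on the branches, weighted by their degrees.

By compactness it suffices to satisfy finitely many of the inequalities defining $Q_\tau$. Taking powers and multiplying by powers of $x$, we may assume that they concern elements $f_i$ of a single $V_d$, with $d$ as large as we like and $v(f_i)=0$. Let $f$ be a general linear combination of the $f_i$. Let $l$ be the least integer greater than $2Cd(\bar\alpha-\alpha)$, and put $h=(f+\lambda_1)/(f+\lambda_2x^{-l})$ for general $\lambda_1,\lambda_2\in k$. On each branch $w$ over $\bar v$ or $\zeta_\alpha$,
\[
w(h)=\min(w(f),0)-\min(w(f),-l)\ge0 .
\]
Thus $\bar v(\Nm_Zh)\ge N_0l$, and \eqref{eq:normest} gives $\zeta_\alpha(\Nm_Zh)>0$. So some branch over $\zeta_\alpha$ has $\min_iw(f_i)=w(f)>-l$, as required.
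\end{proof}

\begin{prop}\label{prop:lip}
Under Assumption \ref{ass}, for every rational $\alpha\in[0,\bar\alpha]$,
\begin{equation}\label{eq:lip}
\Phi(v)\ge\delta/b(\alpha)-C(\bar\alpha-\alpha).
\end{equation}
\end{prop}

\begin{proof}
Replace $v$ as in Lemma \ref{lem:lift}. Since $\Phi\ge0$, we may assume that $\bar\alpha-\alpha$ is small. We first find a valuation $w\in Q_{\tau'}$ over $\zeta=\zeta_\alpha$ with $\tau'\le C(\bar\alpha-\alpha)$ and $A(w)\le A_Y(v)+C\tau'$. Here valuations and filtrations are extended to the admissible ring $\Lambda[\omega^{\pm1}]$ by giving $\omega$ the value $0$. If $\alpha=\bar\alpha$, take $w=v$. Otherwise put
\[
F_\tau(f)=\sup_{\substack{f=\sum f_d\\ f_d\in V_d}}\min_d\bigl(v(f_d)-\tau d\bigr)=\min_d\Bigl(\sup_{g\in f+V_{d-1}}v(g)-\tau d\Bigr),
\]
where $V_{-1}=0$. The second expression follows from the first by telescoping, and it shows that $\oF_\tau(f)$ is concave and continuous in $\tau$. The semivaluations above $F_\tau$ are those of $Q_\tau$. The map $f\mapsto\Tr^e(f\omega)/\omega$ sends $V_d$ into $V_{d'}$ with $d'\le d/q+C$. So $F_\tau$ is $(A_Y(v)+C\tau)$-stable by Lemma \ref{lem:norm}.

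Let $\phi$ be the key polynomial whose value is raised just after $\zeta$. Then $\oF_0(\phi)>\zeta(\phi)$, while $\oF_{C(\bar\alpha-\alpha)}(\phi)\le\zeta(\phi)$ by Lemma \ref{lem:lift}. Choose $\tau'$ with $\oF_{\tau'}(\phi)=\zeta(\phi)$. By concavity, $\oF_\tau(\phi)<\zeta(\phi)$ for $\tau>\tau'$. Lemma \ref{lem:boundary} gives valuations $w_\tau\in Q_\tau$ with $w_\tau(\phi)<\zeta(\phi)$ and $A(w_\tau)\le A_Y(v)+C\tau$. They have a cluster point $w\in Q_{\tau'}$ as $\tau\downarrow\tau'$, and $w(\phi)\ge\zeta(\phi)$. So $w$ restricts to a boundary point of the set $\{\zeta':\zeta'(\phi)\ge\zeta(\phi)\}$ in the Berkovich line. As $\phi$ is irreducible, the only such point is $\zeta$.

The ideal of a divisor of degree $d$ on $Y$ is generated in degree at most $Cd$, so $w(\Delta_1)\ge v(\Delta_1)-C\tau'$. If $h$ is one of $s_0,s,g_i$, then $w(\Div h)\le v(\Div h)+\tau'$, since the quotients $h'/h$ by sections $h'$ of the same bundle lie in $V_1$. This controls $\Delta_2$, $\Gamma$ and $\Div\omega$, and gives $\Phi(w)\le\Phi(v)+C\tau'$.

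We have $v(\Delta_1)\ge1-b-\Phi(v)\ge\epsilon/2$. So $w$ is positive on $\Delta_1$ and on $\Gamma$, and its center lies in $\Xi$. If $\alpha>0$, the center is a point of $\Xi\cap\{s_2=0\}$. If $\alpha=0$, it is a component of $\Xi$. In both cases $\beta$ is smooth there, and $w$ has a center on the regular surface germ $Y\times_{\bA^2}\Spec\cO_\zeta$. The pullback of $\Delta_1$ has bounded intersection with the special fiber, on which $w$ takes the value $1/b(\alpha)$. Lemma \ref{lem:surface}, applied to the crepant boundary, gives $\Phi(w)\ge\delta/b(\alpha)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lct}]
Let $v$ be divisorial. We may assume $v(\Delta^+)\ge A_Y(v)/2$. Let $d\ge\deg\Delta^+$ be an integer, and take $0\neq g\in H^0(\cO_Y(4dq))$ with $\Div g\ge\lfloor4q\Delta^+\rfloor$. Some $\eta\in H^0(\omega_Y(4q))$ has $\Tr^e(g\eta)\ne0$. Indeed, one can take $\eta=y^a\,dy_1\wedge dy_2\wedge dy_3$ with $0\le a_i<q$, where the $y_i$ form a $p$-basis of $K$ and are affine coordinates (or, in case (1), an element of the ground field). For $e\gg0$, Lemma \ref{lem:norm} shows that the divisor $G\in|\omega_Y(4d+4)|$ of $\Tr^e(g\eta)$ has $v(G)\ge A_Y(v)/2$.

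Pass to a bounded log resolution of $G$, with the crepant boundary, and rescale $v$. It now suffices to prove that $\Phi(v)\ge\delta$ whenever $A_Y(v)\le C$ and $v(\Gamma)=1$ for a bounded regular prime divisor $\Gamma$. If the center of $v$ has codimension at most two, this follows from Lemma \ref{lem:surface}. That proves (1).

Suppose then that we have a sequence as in Assumption \ref{ass} with $A_Y(v)\le C$ and $\Phi(v)\to0$. We pass to subsequences freely. Since $A_{\bA^2}(\bar v)\le A_Y(v)$ and $m_{j+1}\ge2m_j$, formula \eqref{eq:tree} gives $\sum_jm_j(\bar\alpha-\alpha_j)\le C$. On the other hand, \eqref{eq:lip} shows that $m_j(\bar\alpha-\alpha_j)\ge\delta$ eventually, for every $j$ such that $m_j$ stays bounded. So there is a last such $j$, and $\bar\alpha-\alpha_{j+1}\to0$. We may assume that $m_j$ and $\alpha_j$ are constant and that $\alpha_{j+1}\to\alpha^*$. Then $\alpha^*>\alpha_j$.

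This already rules out sequences with $v(\fm_o)\to0$. Indeed, in that case $\alpha_1=v(y)=v(\fm_o)$, and $m_1\ge1/\alpha_1$ if $n>0$. So $j=0$ and $\alpha^*=0=\alpha_0$.

In general, \eqref{eq:lip} gives $b(\alpha)(\alpha^*-\alpha)\ge\delta$ for every rational $\alpha\in(\alpha_j,\alpha^*)$. The lower convergents of an irrational number would violate this, so $\alpha^*$ is rational. Moreover $\alpha_{j+1}<\alpha^*$, since otherwise we could take $\alpha=\alpha^*$ in \eqref{eq:lip}.

Let $\zeta^*$ be obtained by raising the value of the last key polynomial of degree $m_j$ to $m_j\alpha^*$. It is extracted from $\bA^2$ by boundedly many point blow-ups. On the resulting surface, $\bar v$ is centered at the intersection of the curve of $\zeta^*$ with its neighbour in the direction of $\ord_x$. The value of $\bar v$ on the first curve is bounded below, and its value on the second tends to zero. Perform the corresponding blow-ups on $Y$. The first center is $\Gamma\cap\{s_2=0\}$ and the others are sections of exceptional ruled surfaces, so we get a bounded smooth threefold. On it, take for $\Gamma$ the divisor over $\zeta^*$. Now either the center of $v$ is a curve, or it is a point $o$ with $v(\fm_o)\to0$. Both cases have been excluded.
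\end{proof}

\section{Birational boundedness}\label{sec:bir}

Let $X$ be an $\epsilon$-lc Fano threefold and $L=-K_X$. We omit pullbacks from the notation. Let $\sigma$ be the Seshadri constant of $L$ at a very general point. Then $\sigma\le4$, because $\sigma>3$ forces $X\cong\bP^3$ \cite{Zh2}. Let $m\ge1$ be minimal with $(m+1)\sigma>6$, and put $H=mL$. The Seshadri constant of $H$ at a very general point lies in $(2,6]$. The system $|H|=|K_X+(m+1)L|$ is birational by the argument of \cite{MS}: the Cartier operator carries sections of $K_X+q(m+1)L$ that separate jets to sections that separate two very general points and tangent vectors.

Choose $s_0,\dots,s_3\in H^0(X,H)$ such that the $y_i=s_i/s_0$ form a separating transcendence basis, and put
\[
\Jac=s_0s_1s_2s_3\cdot\dlog y_1\wedge\dlog y_2\wedge\dlog y_3\in H^0(X,K_X+4H).
\]
Let $X^\circ$ be the part of the smooth locus where $\Jac\ne0$. On a resolution, $\Jac$ is a regular form with values in $4\lfloor H\rfloor$. So every divisor $E$ over $X$ satisfies
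\begin{equation}\label{eq:jac}
\ord_E(\Div_X\Jac)\ge1-A_X(E).
\end{equation}

\begin{lem}\label{lem:diff}
Let $D\sim_\bQ\lambda H$ be effective, with multiplicity $\mu$ along a curve $\gamma$ that meets $X^\circ$. There is an effective $D'\sim_\bQ\lambda'H$ with $\lambda'\le\lambda+7\mu$ that does not contain $\gamma$ and satisfies
\[
\mult_xD'\ge\mult_xD-\mu\quad(x\in X^\circ),\qquad \ord_ED'\ge\ord_ED-2\mu A_X(E)\quad\text{for all }E.
\]
\end{lem}

\begin{proof}
After scaling, $D=\Div f$ with $f\in H^0(X,\lambda H)$. The $s_i$ are \'etale coordinates on the cone over $X^\circ$, so some Hasse derivative $\partial f$ of order $\mu$ in these coordinates does not vanish on $\gamma$. Put $D'=\Div(\Jac^{2\mu}\partial f)$. Only its orders along divisors need checking.

Near a general point of $E$, choose a generator $t$ of $\lfloor H\rfloor$ and \'etale coordinates $x_1,x_2,x_3$, with $E=\{x_1=0\}$ and $x_2,x_3$ units. Let $\theta\ge 0$ be the coefficient of $E$ in $H-\lfloor H\rfloor$. Substitute $t(1+\xi_0)$ for $t$ and $x_i(1+\xi_i)$ for $x_i$. This changes $s_i$ by $tP_i(\xi)$, where $P_i\in\cO_E[[\xi]]$. The Jacobian of the $P_i$ at $\xi=0$ has order $\nu=\ord_E(\Div_X\Jac)+A_X(E)-4\theta$. The coefficients of degree $l$ in the inverse power series have order at least $-2l\nu$. So $\partial$ lowers $\ord_E\Div_Xf$ by at most $\mu\theta+2\mu\nu$, which gives the stated inequality. If $E$ lies on $X$, the same computation with $x_1+\xi_1$ in place of $x_1(1+\xi_1)$ gives $\ord_ED'\ge0$.
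\end{proof}

\begin{lem}\label{lem:alpha}
Let $X\dashrightarrow T$ be a dominant map to a point or a curve, with geometrically integral generic fiber. Assume that $H$ has bounded volume on the general fiber. Then $v(G)\le CA_X(v)$ for all effective $G\sim_\bQ H$ and all $v$ trivial on $k(T)$. If $T$ is a point, the image of $|H|$ has a bounded resolution on which the divisors exceptional over $X$ have bounded total degree and bounded $A_X$.
\end{lem}

\begin{proof}
Choose an effective $\Delta_X\sim_\bQ L$ with $A_{X,\Delta_X}\ge A_X/2$. An average of many general members of a free multiple of $L$ will do, since it has small multiplicities on a log resolution of $X$. The image of the generic fiber under $|H|$ has bounded degree. Let $Y$ be a bounded regular model of it, and let $\Delta$ be the crepant boundary of $(X,\Delta_X)$ on $Y$. For effective $G\sim_\bQ H$, the trace $G_Y$ on $Y$ of the pullback of $G$ has bounded degree. So $\deg\Delta^+$ is bounded, by \eqref{eq:jac}.

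Suppose $T$ is a point. Then $\Delta\equiv-K_Y$, so $\deg\Delta^-$ is bounded too. The divisor $\Delta^-$ is exceptional over $X$, and we bound the exceptional divisors by a variant of the argument in \cite{HMX}. Let $X'$ be the normalized image of $|H|$, with hyperplane class $M$. Let $\Sigma'$ be the sum of its divisors that are exceptional over $X$. Take a common resolution $\rho:W\to X'$, and let $\Sigma_W$ be the strict transform of $\Sigma'$. For $e\gg0$, the $e$-th Frobenius pushforward of $\rho_*\omega_W(\Sigma_W)\otimes\cO(4qM)$ is $0$-regular, hence globally generated. Applying $\Tr^e$, we see that the moving part $N$ of $|K_W+\Sigma_W+4M|$ pushes forward to the class $K_{X'}+\Sigma'+4M$. Similarly $K_{X'}+4M$ is effective. Pushing forward to $X$ shows that $K_X+4H-N$ is effective. So $\Sigma'\cdot M^2\le N\cdot M^2\le4H^3$.

In both cases Theorem \ref{thm:lct} applies. Since $H$ is nef, the negativity lemma gives $v(G)\le v(G_Y)\le CA_Y(v)\le CA_{Y,\Delta}(v)\le CA_X(v)$.
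\end{proof}

\begin{prop}\label{prop:vol}
The volume $H^3$ is bounded.
\end{prop}

\begin{proof}
Put $N=\lceil60/\epsilon\rceil$ and $t=101N$, and suppose that $H^3$ is very large. Call a surface $S\subset X$ \emph{small} if $H^2\cdot S\le2t^3$.

\emph{Case 1: a small surface passes through a very general point.} Suppose that two of them, $S$ and $S'$, pass through that point. Their strict transforms on a resolution move, and they meet in a curve of $H$-degree at least $2$. The Hodge index theorem gives $(4t^3)^2\ge H^3\cdot(H\cdot(S+S')^2)\ge4H^3$, which is false. So the surface is unique, and these surfaces are the general fibers of a rational map $f:X\dashrightarrow T$ to a curve. After Stein factorization the generic fiber is geometrically integral, because the base is a curve over a perfect field.

By \cite[Lemma 3.6]{Zh}, $H-\lambda S$ is $\bQ$-effective for a general fiber $S$ and $\lambda<H^3/6t^3$. So for two general fibers there is $D\ge2S_1+2S_2$ with $D\sim_\bQ\eta H$, where $\eta\to0$ as $H^3\to\infty$. By Lemma \ref{lem:alpha}, the locus $Z$ of Proposition \ref{prop:conn} for $(X,D)$ does not dominate $T$. It contains $S_1$ and $S_2$. By part (1) of that proposition, no fiber of the resolution over $X$ dominates $T$, so $f$ is a morphism.

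Its generic fiber is an $\epsilon$-lc del Pezzo surface over a field $\kappa$ with $[\kappa:\kappa^p]=p$. The canonical divisors of such surfaces have bounded Cartier index \cite[Corollary 4.3]{BTW}. As $m^2K_S^2\le2t^3$, the number $m$ is bounded. So $\eta m\le1$, and Proposition \ref{prop:conn}(2) is contradicted.

\emph{Case 2: no small surface passes through a very general point.} Let $x,y$ be very general. Consider the effective $D\sim_\bQ H$ with multiplicity at least $t$ at both points. If a surface $S$ has coefficient at least $1$ in all of them, then \eqref{eq:KT} gives $H^3-2t^3\le\vol(H-S)\le H^3-H^2\cdot S$, so $S$ is small. By averaging general members, we may therefore choose $D$ so that
\begin{equation}\label{eq:coeff}
\text{every component of $D$ through $x$ or $y$ has coefficient less than }1 .
\end{equation}

Call a curve $\gamma$ \emph{short at $x'$} if $H\cdot\gamma\le7\mult_{x'}\gamma$. Such a curve exists at every very general point $x'$. Intersecting it with the divisor $D'$ of Lemma \ref{lem:diff} gives
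\[
\mult_\gamma D\ge(\mult_{x'}D-7)/50 .
\]
So a curve $\gamma$ that is short at $x$ has $\mult_\gamma D>2N$, and a curve that is short at a very general point of $\gamma$ has multiplicity at least $1$ in $D$. If the latter curves could be chosen different from $\gamma$, they would sweep out a surface through $x$ violating \eqref{eq:coeff}. Hence the short curve at a very general point is unique, and it is short at its own very general points. These curves have $H$-degree at most $7$. They are the reduced general fibers of a contraction $f:W\to T$ onto a surface, where $\pi:W\to X$ is a log resolution.

Let $T^\circ$ be a dense open set over which the reduced fibers $\gamma_b$ are irreducible curves of $H$-degree at most $7$ that meet the locus where $W$ and $X^\circ$ are isomorphic. Let $E$ be a divisor whose center on $W$ meets $\gamma_b$, where $b\in T^\circ$, and put $\mu=\mult_{\gamma_b}D$. The divisor $\pi^*D'$ given by Lemma \ref{lem:diff} has multiplicity at most $7(1+7\mu)$ at every point of $\gamma_b$. Since $A_W\le A_X/\epsilon$,
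\[
\ord_ED\le\bigl(2\mu+7(1+7\mu)/\epsilon\bigr)A_X(E).
\]
So $A_X(E)<\ord_E(D/N)$ forces $\mu\ge1$. Let $Z$ be the locus of Proposition \ref{prop:conn} for $(X,D/N)$, on a resolution that dominates $W$. It has components mapping onto the short curves through $x$ and $y$. By \eqref{eq:coeff}, the points $f(x)$ and $f(y)$ are isolated in $f(Z)$.

If a $\pi$-exceptional divisor dominates $T$, a very general point of it lies on a curve contracted by $\pi$ and not by $f$. We can then choose $x$ and $y$ on distinct short curves that meet in $X$. This contradicts Proposition \ref{prop:conn}(1). Otherwise $K_W=-L$ on the generic fiber of $f$, which is therefore a conic. Then $L\cdot\gamma_b\ge1$, so $m\le7\le N$, and this contradicts Proposition \ref{prop:conn}(2).
\end{proof}

\begin{cor}\label{cor:model}
The number $m$ is bounded. There are a bounded log smooth pair $(Y,\Sigma)$ and a birational contraction $Y\dashrightarrow X$ with the following properties.
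\begin{enumerate}
\item For $l\ge5$, the base ideal $\mathfrak b$ of $|(lm-1)L|$ satisfies $v(\mathfrak b)\le CA_X(v)$ for all $v$, with $C$ independent of $l$. Here $v(\mathfrak b)$ means the least value of $v$ on a member of the system.
\item Every nontrivial $\bZ$-valued valuation with $A_X(v)<1+\epsilon/2$ is a multiple of $\ord_P$ for a divisor $P$ on $Y$.
\item $\Sigma$ supports a canonical divisor and contains the divisors exceptional over $X$, and these have bounded $A_X$. Moreover $Y\setminus\Sigma\cong\{c\ne0\}\subset X$ for some $c\in H^0(X,n_0L)$ with $n_0$ bounded.
\end{enumerate}
\end{cor}

\begin{proof}
By Proposition \ref{prop:vol}, Lemma \ref{lem:alpha} applies with $T$ a point.

For (1), choose $g\in H^0(q(l-4)H)$ with $v(g)$ bounded as $e\to\infty$. Write $g=\sum g_a^qy^a$ with $0\le a_i<q$. Each $g_a\Jac$ is a section of $K_X+lH$, because it is $\Tr^e$ of the regular section $g\,y^{-a}(s_0s_1s_2s_3)^{q-1}\Jac$. For some $a$ its value is at most $v(g)/q+3v(s_0)+v(\Jac)$, and this is at most $CA_X(v)$ for $e\gg0$.

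For (2), fix a bounded $n=lm-1$ with $v(\mathfrak b)/n\le A_X(v)/2$. Take a bounded log smooth model $(Y,\Sigma)$ on which the moving part of $|nL|$ is free, and such that $\Sigma$ contains the exceptional and fixed divisors. Then $A_X(v)-v(\mathfrak b)/n$ is the log discrepancy for a boundary on $Y$ that is at most $(1-\epsilon/2)\Sigma$. After boundedly many blow-ups of strata, the crepant pullback of $(Y,(1-\epsilon/2)\Sigma)$ has disjoint positive components \cite[Proposition 2.36]{KM}. A $\bZ$-valued valuation centered in codimension at least two then has $A_X\ge1+\epsilon/2$. In particular every prime divisor of $X$ appears on $Y$.

Property (2) survives further blow-ups. To get (3), enlarge $\Sigma$ to the support of a member of a bounded multiple of the moving part of $|H|$ that contains $\Sigma$, a canonical divisor, an ample divisor and the fixed part of $|H|$. Then resolve.

Finally, let $D_Y$ be the strict transform of a member of $|H|$. It is bounded, and $K_Y+D_Y/m$ is numerically a combination of exceptional divisors. Such a relation holds on all fibers of a connected family once it holds on one. Two different values of $m$ would make $D_Y$ numerically exceptional, which is impossible as $H^3>0$. So $m$ is bounded.
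\end{proof}

\section{Boundedness}\label{sec:bdd}

The volume bound in Theorem \ref{thm:main} is now known. Let $X_i$ be a sequence of $\epsilon$-lc Fano threefolds. It remains to find a subsequence on which a fixed multiple of $L=-K_{X_i}$ is Cartier and very ample.

After passing to a subsequence, the models $(Y_i,\Sigma_i)$ of Corollary \ref{cor:model} are the fibers, over points $b_i$, of a log smooth family $(\mathcal Y,\Sigma)\to B$. We may assume that $B$ is smooth and irreducible, and that every proper closed subset of $B$ contains $b_i$ for only finitely many $i$. We freely shrink $B$, replace it by a generically finite cover, and pass to further subsequences. So we may assume that the components of $\Sigma$ have irreducible fibers, and that the same components are exceptional for all $i$. We may also assume that $c$ and a relative $3$-form $\omega$, both invertible off $\Sigma$, are defined on $\mathcal Y$. Let $\eta$ be the geometric generic point of $B$.

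\subsection{Lifting sections}

At the generic point of each curve of singularities of $X_i$, take the minimal resolution. Its exceptional divisors $E_l$ have log discrepancies $a_l\in[\epsilon,1]$, so they are components of $\Sigma_i$. Klt surface singularities are rational \cite{Kol}. So by adjunction the integers $-E_l^2/h^0(\cO_{E_l})$ are at most $2/\epsilon$. Negative definiteness then bounds all the integers $E_l\cdot E_{l'}/h^0(\cO_{E_l})$. We may thus assume that these numbers, and hence the $a_l$, do not depend on $i$.

Put $\Theta=\sum(1-a_l)E_l$. Fix an effective integral divisor $Z=\sum z_lE_l$ with $-Z$ ample on these minimal resolutions, and fix $r>0$ with $r\Theta$ integral. Let $U\subset\mathcal Y$ be the complement of the exceptional components other than the $E_l$. For $n,j\ge0$ put
\[
D_{n,j}=-n(K_{\mathcal Y/B}+\Theta)-jZ,\qquad R_i^{n,j}=H^0(U_i,D_{n,j})u^j,\qquad R_\eta^{n,j}=H^0(U_\eta,D_{n,j})u^j .
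\]
Thus $R_i^{n,j}$ consists of the sections of $nL$ on $X_i$ that have order at least $jz_l$ along each $E_l$. Replacing $c$ by a power, we assume that $r\mid n_0$ and $cu\in R_\eta^{n_0,1}$.

For each $i$ choose an arc $\Spec k[[s]]\to B$ that sends the closed point to $b_i$ and the generic point to the generic point. The \emph{specialization} of a space of sections on the generic fiber consists of the restrictions to $Y_i$ of its elements that are regular along $Y_i$. It has the same dimension as the original space. The order of a section along a component of $\Sigma$ can only increase under restriction. Let $S_i\subset R_i$ be the specialization of $R_\eta$. The poles along the exceptional components are bounded uniformly in $i$, so for each fixed degree we have $S_i^{n,j}=R_i^{n,j}$ for $i\gg0$.

On the total space over $k[[s]]$, the operator $f\mapsto\Tr^e(f\wedge\dlog s)/\dlog s$ lifts the Cartier operator of $Y_i$. It sends sections of $D_{qn+q-1,qj}$ to sections of $D_{n,j}$ whenever the latter divisor is integral. Hence
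\begin{equation}\label{eq:sat}
\text{if $f\in S_i$ and $\Tr^ef$ has degree $(n,j)$ with $r\mid n$, then }\Tr^ef\in S_i .
\end{equation}

We consider two versions of the following construction:
\begin{enumerate}
\item[(I)] $S=\bigoplus_nS_i^{n,0}$ and $\hat c=c$;
\item[(II)] $S=S_i$ and $\hat c=c^2u$.
\end{enumerate}
In both, $S[\hat c^{-1}]$ is the admissible ring of the affine variety $Y_i\setminus\Sigma_i$. On it we put $F(f)=\max\{l\in\bZ:f\in\hat c^{\,l}S\}$.

\begin{prop}\label{prop:lift}
For $i\gg0$ and any choice of arcs, $\oF(f)\ge0$ for all $f\in R_i^{n,0}$ in version {\rm(I)}, and for all $f\in R_i^{n,j}$ with $n_0j\le n$ in version {\rm(II)}.
\end{prop}

\begin{proof}
We prove (I) first and then (II), by the same argument. Call an element \emph{divisible} if its first degree is a multiple of $r$. We can adjust the degree in \eqref{eq:sat} by multiplying $f$ by the $q$-th power of one of finitely many units $c^N\omega^{l}\in S$. So $F$ is $a$-stable for some $a$, and $\partial F$ consists of valuations. Also, for a divisible $f$ and a log form $J$,
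\begin{equation}\label{eq:crit}
\text{if $f$ and $f/J$ lie in $S[\hat c^{-1}]$ and $\oF(f/J)>0$, then }f\in S .
\end{equation}
Indeed, $(f/J)^{q-1}f\in S$ for $e\gg0$, and $\Tr^e$ sends this element to $f$.

Suppose that for infinitely many $i$, some $w\in\partial F$ is negative on one of the elements in the statement. Put $v=w|_K$, and write
\[
w(f)=v(\Div_{X_i}f)-\alpha n-\beta j\qquad\text{for $f$ of degree }(n,j).
\]
Then $\alpha n+\beta j>0$ for some $(n,j)$ with $n_0j\le n$. As $w\ge0$ on $c$ (and on $cu$ in version (II)), we get $v(\Div_{X_i}c)>0$. So $v$ is nontrivial and centered in $\Sigma_i$. For a fixed large $n=lm-1$ we have $S_i^{n,0}=R_i^{n,0}$, so Corollary \ref{cor:model}(1) gives $\alpha n\le CA_{X_i}(v)$. Therefore
\begin{equation}\label{eq:close}
A(w)=A_{X_i}(v)-\alpha>A_{X_i}(v)/(1+\epsilon/2)>0 .
\end{equation}

\emph{Step 1: no divisible $f$ has $-A(w)<w(f)<0$.} Otherwise choose $J$ with $w(f/J)>0$. Choose a divisible $h\in S$ such that $hf$ and $hf/J$ lie in $S[\hat c^{-1}]$. Replacing $h$ by a power, we may assume that $w(h)$ is very close to an integer. Take $g$ as in Lemma \ref{lem:boundary}(2) for a small neighbourhood of $w$. Take a large multiple $N$ of $r$ such that $N\oF(g)$ is very close to an integer. By \eqref{eq:peak}, for a suitable $l$ the element $f'=\hat c^{-l}g^Nhf$ has $\oF(f')<0<\oF(f'/J)$. This contradicts \eqref{eq:crit}.

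\emph{Step 2: there are finitely many possibilities for $w$.} By Step 1, a multiple $w'$ of $w$ is $\bZ$-valued on divisible elements and has $A(w')\le1$. By \eqref{eq:close} and Corollary \ref{cor:model}(2), $w'|_K=d\ord_P$ for a component $P$ of $\Sigma_i$, and $d\le2/\epsilon$. So
\begin{equation}\label{eq:facet}
w'(f)=d\ord_P(\Div_{Y_i}f)-\alpha'n-\beta'j,
\end{equation}
where $r\alpha'$ and $\beta'$ are integers and $d-\alpha'=A(w')\in(0,1]$. In version (II) we know from (I) that $w\ge0$ on all $R_i^{n,0}$, so $\alpha\le0$. Hence $0<\beta'\le w'(c)$. This leaves finitely many tuples $(P,d,\alpha',\beta')$.

The same reasoning applies to all points of $\partial F$ near $w$, so $w$ is isolated in $\partial F$. We may assume that the tuple is the same for infinitely many $i$. Each element of $R_\eta$ specializes, for $i\gg0$, to an element of $S_i$ with the same order along $P$. So formula \eqref{eq:facet} defines a valuation $w'$ that is nonnegative on $R_\eta$ (on its part with $j=0$ in version (I)).

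\emph{Step 3: contradiction.} Let $f_1,\dots,f_t$ be divisible with $w(f_\nu)=0$. Choose $J$ with $w(J)<0$. The construction of Step 1, with the neighbourhood $\{w\}$, gives a divisible $g$ with $w(g)=0$ and $\oF(gf_\nu/J)>0$ for all $\nu$. By \eqref{eq:crit}, all $gf_\nu$ lie in $S$.

Apply this to $1,y_1,y_2,y_3\in K$, where the $y_\nu$ are algebraically independent units at $P$ and $y_1,y_2$ remain independent on $P$. Let $(n,j)=\deg g$. Lifts of $g,gy_1,gy_2,gy_3$ have $w'\le0$ by semicontinuity, hence $w'=0$. So the moving part $M$ of $R_\eta^{n,j}$, taken on a resolution, is big, and its birational contraction does not contract $P$. For $l\gg0$ there is then a section of $lM+P$ that is not a section of $lM$. It gives an element of degree $l(n,j)$ with $w'<0$, which cannot lie in $R_\eta$. The only condition it can violate is the one along $P$. So $P$ meets $U$, and $g$ does not vanish on $P$ as a section of $D_{n,j}$.

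The difference between $w'(f)$ and $d$ times the order along $P$ of $f$, as a section of $D_{\deg f}$, is a linear function of $\deg f$. We have shown that it vanishes at $\deg g$. We may enlarge the list of the $f_\nu$ by their products with any divisible element $h$ with $w(h)=0$. Then the function also vanishes at $\deg g+\deg h$. These degrees $\deg h$ form a subgroup of finite index, so the function is zero. Thus $w\ge0$ on $R_i$, a contradiction.
\end{proof}

If $V$ is a finite dimensional space of elements as in the proposition, then looking at monomials in a basis gives
\begin{equation}\label{eq:almost}
\hat c^{\,o(l)}\,V^l\subset S\qquad(l\to\infty).
\end{equation}

Fix one index for which Proposition \ref{prop:lift} holds, and call it $0$. Over the complement of a finite subset of $X_0$, the minimal resolutions along the singular curves spread out to a projective morphism from a smooth variety $W^\circ$. The varieties $W^\circ$ and $U_0$ have the same prime divisors.

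\begin{lem}\label{lem:M}
There is a divisor $D=D_{n,j}$ such that the system $M=H^0(U_\eta,K+7D)$ has no base points outside $\Sigma$, and such that its specialization $M_0$ defines an injective morphism on $W^\circ$.
\end{lem}

\begin{proof}
Take $n\gg j\gg0$ sufficiently divisible. Then $V=H^0(W^\circ,D)$ embeds $W^\circ$, and it contains $f_0=c^{n/n_0}u^j$, which has $F(f_0)\ge1$. The section $\omega f_0^7$ of $M$ has no zeros outside $\Sigma$.

Fix a small $\theta>0$ and put $a=\lceil\theta q\rceil$. By \eqref{eq:almost}, for $e\gg0$ the space $f_0^aV^{7q-a}$ lies in $\hat c^{N}S_0$, with $N$ as large as we like. So the elements of $\omega f_0^aV^{7q-a}$ lift to sections of $K+7qD$ on $U$ over $k[[s]]$, and their images under $\Tr^e$ lie in $M_0$. For small $\theta$, the divisor of $\omega f_0^a$ has multiplicity less than $q$ everywhere on $W^\circ$. So $\Tr^e(\omega f_0^a\cdot{-})$ is locally surjective. The space $V^{7q-a}$ surjects onto $\cO/\fm_x^{[q]}\oplus\cO/\fm_y^{[q]}$ for any two points $x\neq y$ of $W^\circ$. Hence $M_0$ surjects onto $k(x)\oplus k(y)$.
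\end{proof}

\subsection{Zariski decomposition}

Blowing up $\mathcal Y$ inside $\Sigma$, we assume that the moving part of $M$ is free on $Y_\eta$. This does not change the rings $R_\eta$ and $R_i$. In intersection numbers, a linear system now stands for its moving part on a resolution. Let $N_n$ be $\frac1n$ times the moving part of $R_\eta^{n,0}$. Limits are taken over increasingly divisible $n$. The traces of the $N_n$ on $Y_\eta$ converge to
\[
L_\infty=-K-\sum_{P\subset\Sigma}\sigma_PP,
\]
where $\sigma_P$ is the infimum of $\frac1n\ord_P(\Div_{Y_\eta}f)$ over all $n$ and $f\in R_\eta^{n,0}$.

Intersection numbers of moving parts can only drop under specialization, because isolated intersection points outside the base loci deform. By \eqref{eq:almost} in version (I), for any linear systems $M',M''$ on $Y_\eta$ we have
\begin{equation}\label{eq:lsc}
\lim N_n^3\ge L^3,\qquad\lim N_n^2\cdot M'\ge L^2\cdot M_0',\qquad\lim N_n\cdot M'\cdot M''\ge L\cdot M_0'\cdot M_0'' .
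\end{equation}
Here the right hand sides are computed on $X_0$, and we allow finite extensions of $k[[s]]$.

\begin{prop}\label{prop:nef}
The divisor $L_\infty$ is nef on $Y_\eta$.
\end{prop}

\begin{proof}
We first show that
\begin{equation}\label{eq:usc}
\lim N_n\cdot M^2\le L\cdot M_0^2 .
\end{equation}
For small rational $t>0$, the number $(N_n+tM)^3$ is at most the volume of $D_{1,0}+t(K+7D)$ on $U_\eta$, and hence at most its volume on $U_0$. Resolve $M_0$ without changing $W^\circ$. As $M_0$ is free on $W^\circ$, the latter volume is at most $\vol(L+tM_0+tG)$, for a fixed divisor $G$ lying over a finite subset of $X_0$. We have $G\cdot(L+tM_0)^2=O(t^2)$. So \eqref{eq:KT} gives
\[
\lim(N_n+tM)^3\le(L+tM_0)^3+O(t^3).
\]
Comparing coefficients and using \eqref{eq:lsc}, we get \eqref{eq:usc}.

Let $\gamma\subset Y_\eta$ be a curve, and let $\varphi$ be the morphism defined by $M$. Let $M'$ be the system of forms of large degree $l$ that vanish on $\varphi(\gamma)$, and let $I=lM-M'$ be its base divisor on a resolution. Let $\mu_n$ be $\frac1n$ times the multiplicity along $\gamma$ of the moving part of $R_\eta^{n,0}$ on $Y_\eta$. The base ideal of $M'$ is contained in the ideal of $\gamma$. So for every nef divisor $G$ on $Y_\eta$,
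\[
N_n\cdot I\cdot G\ge\mu_n\,(G\cdot\gamma).
\]
By Lemma \ref{lem:M}, the base locus of $M_0'$ in $W^\circ$ has dimension at most $\dim\varphi(\gamma)$.

If $\varphi(\gamma)$ is a curve, then $L\cdot M_0\cdot M_0'=lL\cdot M_0^2$. By \eqref{eq:lsc} and \eqref{eq:usc} we get $N_n\cdot I\cdot M\to0$, and so $\mu_n\to0$.

If $\varphi(\gamma)$ is a point, then $L\cdot M_0'^2=l^2L\cdot M_0^2$. In the same way we get $N_n\cdot I\cdot(lM+M')\to0$. Both terms are nonnegative, so $N_n\cdot I\cdot M\to0$ and $N_n\cdot I^2\to0$. The numbers $N_n\cdot M^2$ are bounded away from zero, so the Hodge index theorem gives $N_n\cdot I\cdot G\to0$ for ample $G$. Again $\mu_n\to0$.

An effective divisor with multiplicity $\mu$ along $\gamma$ has degree at least $-C_\gamma\mu$ on $\gamma$, where $C_\gamma$ depends only on $\gamma$. Hence $L_\infty\cdot\gamma\ge0$.
\end{proof}

\begin{prop}\label{prop:morphism}
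For $i\gg0$ the map $\pi_i:Y_i\dashrightarrow X_i$ is a morphism, and $\pi_i^*L=L_\infty$. In particular $L_\infty$ is a $\bQ$-divisor.
\end{prop}

\begin{proof}
Let $L_i=-K-\sum\sigma_{P,i}P$ be the trace on $Y_i$ of the pullback of $L$. By \eqref{eq:almost} and semicontinuity, $\sigma_{P,i}\ge\sigma_P$. Specializing fixed sections gives $\limsup\sigma_{P,i}\le\sigma_P$. So $G_i=L_\infty-L_i$ is effective and tends to zero. It is exceptional over $X_i$, since $\sigma_{P,i}=\sigma_P=0$ for the other components.

Let $G$ be relatively very ample on $\mathcal Y$. The first inequality of \eqref{eq:lsc} holds for every $i\gg0$, so $L_\infty^3\ge L^3$. Semicontinuity of the volume and \eqref{eq:KT} give
\[
(L_\infty+tG)^3\le\vol_{Y_i}(L_\infty+tG)\le(L^3+tL^2\cdot G)^3/(L^3)^2\qquad(t>0).
\]
Letting $t\to0$, we get $L_\infty^2\cdot G\le L^2\cdot G$.

On a common resolution, write $L_i=L+E$. The divisor $E$ is effective, and it is exceptional over both $Y_i$ and $X_i$. Then $L^2\cdot G=L_i^2\cdot G+E^2\cdot G$, and therefore
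\begin{equation}\label{eq:last}
0\le-2L_\infty\cdot G_i\cdot G+G_i^2\cdot G+E^2\cdot G .
\end{equation}
Here $E^2\cdot G\le0$, with equality only if $E$ lies over a finite subset of $Y_i$. Split $G_i=G'+G''$, where $G'$ collects the components with $L_\infty\cdot P\cdot G>0$. By the Hodge index theorem, $G''^2\cdot G\le-\delta\|G''\|^2$. So the first two terms of \eqref{eq:last} add up to at most
\[
-\delta\|G'\|+C\|G'\|\,\|G_i\|-\delta\|G''\|^2 .
\]
For $i\gg0$ it follows that $G_i=0$ and that $E$ lies over a finite subset of $Y_i$. A multiple of $L_i$ then has finite base locus, so $L_i$ is nef. The negativity lemma over $X_i$ gives $E=0$. As $L$ is ample, $\pi_i$ is a morphism.
\end{proof}

We can now complete the proof of the main theorem.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $N$ be a Cartier multiple of $L_\infty$. It is nef and big on $Y_\eta$. Let $\bE$ be the union of the subvarieties of $Y_\eta$ on which $N$ is not big, with the reduced structure. By \cite{CMM}, $\bE$ is the base locus of $|lN-G|$ for some $l$ and some ample $G$. So for $i\gg0$ its specialization $\bE_i$ is the exceptional locus of $\pi_i$.

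We claim that a fixed multiple of $N|_{\bE_i}$ is free. Let $f:\bE_i\to T$ be the Stein factorization of $\bE_i\to X_i$. The scheme $T$ is reduced of dimension at most one, and $h^1(\cO_T)\le h^1(\cO_{\bE_i})$ is bounded. Some multiple of $N$, a priori unbounded, descends to an ample line bundle on $T$. This defines a rational degree $d_j>0$ of $N$ on each curve $T_j\subset T$.

Let $\bE^j$ be the union of the components of $\bE_i$ that dominate $T_j$. Its generic fiber has $\chi(\cO)=1$ over $k(T_j)$, because klt surface singularities are rational. So the integer valued polynomial $\chi(\bE^j,lN)$ is linear with slope $d_j$, and $d_j\in\bZ$. Choose a line bundle $N_T$ on $T$ with these degrees. Then $N-f^*N_T$ is numerically trivial on $\bE_i$. Since $\Pic^\tau$ is of finite type in families \cite[Exp.~XIII]{SGA6}, a bounded multiple of it lies in $\Pic^0(\bE_i)$.

By Corollary \ref{cor:H1} and the Leray spectral sequence, $H^1(T,\bQ_\ell)\to H^1(\bE_i,\bQ_\ell)$ is surjective. So the smooth connected commutative group $\Pic^0(\bE_i)_{\rm red}/f^*\Pic^0(T)$ has zero $\ell$-adic Tate module, and it is therefore unipotent. Its dimension is bounded, so a bounded power of $p$ kills it. Hence a bounded multiple of $N|_{\bE_i}$ is the pullback of an ample line bundle on $T$. As $h^1(\cO_T)$ is bounded, a bounded power of this bundle is free \cite{CFHR}. This proves the claim.

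The points $b_i$ are dense in $B$, so by cohomology and base change $N|_\bE$ is semiample on the generic fiber. Keel's theorem \cite[Theorem 0.2]{Keel} says that a nef line bundle in characteristic $p$ is semiample if its restriction to $\bE$ is. So $N$ defines a birational contraction $\mathcal Y\to\mathcal X$ over an open subset of $B$. After shrinking $B$, the fibers of $\mathcal X$ are normal and a fixed multiple of $N$ descends to a relatively very ample line bundle. By Proposition \ref{prop:morphism}, $\mathcal X_{b_i}\cong X_i$, and this line bundle restricts to a fixed multiple of $-K_{X_i}$.
\end{proof}

\end{document}
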